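\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title{Closed coisotropic submanifolds in a given isotopy class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a closed submanifold of a symplectic manifold, of codimension at least three and of more than half the ambient dimension, is isotopic to a coisotropic submanifold if and only if it satisfies a homotopy-theoretic condition. The isotopy can be confined to an arbitrarily small neighbourhood. In particular, such coisotropic submanifolds survive every cohomologically trivial deformation of the symplectic form. The theorem fails in codimension two and for Lagrangian submanifolds.
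\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

We ask which closed submanifolds of a symplectic manifold $(W,\omega)$ can be deformed to coisotropic ones.

The $\mathcal C^1$-small deformations of a coisotropic submanifold are the Maurer-Cartan elements of an $L_\infty[1]$-algebra found by Oh and Park \cite{OP}; see \cite{CF} for Poisson manifolds and \cite{SZ} for convergence. This deformation problem is obstructed \cite{Z,OP}, even if the ambient structure may vary \cite{SZ}. It becomes unobstructed if the characteristic foliation is prescribed \cite{Ge}. None of this addresses large deformations, or existence. There the two extreme cases behave in opposite ways: every hypersurface is coisotropic, while Lagrangian submanifolds are constrained by holomorphic curves \cite{Gr85,LS}. In between, rigidity is known under extra hypotheses such as stability \cite{Gi}, and we know of no general existence theorem in the literature.

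In this paper we prove that in codimension at least three, and outside the Lagrangian case, the only obstruction is homotopy-theoretic; see \S\ref{sec:thm}. The proof first constructs a suitable pre-symplectic form (\S\ref{sec:pre}) and then embeds it (\S\ref{sec:twist}). As consequences, the graph of any section of the normal bundle is approximated by coisotropic submanifolds, whether or not it solves the Maurer-Cartan equation, and $S^3\times S^2$ is a coisotropic submanifold of $\RR^8$; see \S\ref{sec:app}.

The formal data are those of Haefliger \cite{H} and of Thurston's existence theorem for foliations \cite{Th}, with a transverse symplectic structure added. Our tools are McDuff's theorem in corank one \cite{McD}, the wrinkling theorem of Eliashberg and Mishachev \cite{EM1}, and Gromov's theorem on isosymplectic embeddings \cite{Gr86}. Wrinkles were used to construct foliations in \cite{EM2}, and defects of codimension two like ours appear in \cite{Th,Me}. The idea of inserting one germ into the formal data, and using it to fill all remaining holes, is borrowed from overtwisted contact structures \cite{BEM}.

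\section{The existence theorem}\label{sec:thm}

We define formally coisotropic embeddings and state the main result. Then we reduce it to two propositions, which are proved in the next two sections.

Throughout, $q\ge1$, and ``near'' means ``on a neighbourhood of''. On $\RR^{2q}$ we use coordinates $u=(\tau,v,u')$ with $\omega_{st}=d\tau\wedge dv+\omega_{st}'$, where $\omega'_{st}$ is the standard form in $u'$. A closed $2$-form of constant rank $2q$ on a manifold of dimension $2q+k$ is called \emph{pre-symplectic of corank $k$}. Its kernel is tangent to a foliation with $k$-dimensional leaves. A submanifold of codimension $k$ in a symplectic manifold of dimension $2q+2k$ is coisotropic exactly when it inherits such a form.

\begin{defi}
A \emph{symplectic Haefliger structure} $\cH$ on $M$ consists of an open cover, smooth maps $f_i\colon M_i\to\RR^{2q}$, and a cocycle of germs of symplectomorphisms relating the $f_i$. It determines a closed form $\omega_\cH=f_i^*\omega_{st}$ and a symplectic vector bundle $(\nu,\omega_\nu)$, glued from the $f_i^*T\RR^{2q}$.

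A \emph{formal pre-symplectic structure} is a pair $(\cH,\Phi)$, where $\Phi\colon TM\to\nu$ is a surjective bundle map. It is \emph{genuine} where $\Phi=df_i$. Genuine structures are the same thing as pre-symplectic forms.
\end{defi}

\begin{defi}
An embedding $\iota\colon C^{2q+k}\to(W^{2q+2k},\omega)$ is \emph{formally coisotropic} if $C$ has a formal pre-symplectic structure $(\cH,\Phi)$ such that:
\begin{enumerate}
\item $[\omega_\cH]=\iota^*[\omega]$;
\item $d\iota$ is homotopic, through injective bundle maps covering $\iota$, to a map $G$ with $G^*\omega=\Phi^*\omega_\nu$.
\end{enumerate}
\end{defi}

\begin{thm}\label{main}
Let $q\ge1$ and $k\ge3$, and let $\iota\colon C^{2q+k}\to(W^{2q+2k},\omega)$ be an embedding of a closed manifold. The following statements are equivalent:
\begin{enumerate}
\item $\iota$ is formally coisotropic.
\item $\iota$ is isotopic to a coisotropic embedding.
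\item $\iota$ is isotopic to a coisotropic embedding inside every neighbourhood of $\iota(C)$.
\end{enumerate}
\end{thm}

\begin{proof}
Being formally coisotropic is invariant under isotopy, so only (1)$\Rightarrow$(3) needs proof. We may assume that $C$ is connected and that $W$ is a tubular neighbourhood of it.

Proposition \ref{prop:pre} below gives a pre-symplectic form $\omega_C$ which is cohomologous to $\iota^*\omega$ and homotopic to $\Phi^*\omega_\nu$. It contains a certain germ, called an everter, whose core lies in a ball. A homotopy of $2$-forms of constant rank is induced by a path of automorphisms of $TC$, so we may assume $G^*\omega=\omega_C$.

Extend the homotopy from $d\iota$ to $G$ to a path $G_s$ of automorphisms of $TW|_C$ with $G_0=\id$. The non-degenerate form $G_1^*\omega$ restricts to the closed form $\omega_C$. Hence it is the value along $C$ of a closed form $\omega_0$, which is symplectic after shrinking $W$. Now $C$ is coisotropic for $\omega_0$, the difference $\omega-\omega_0$ is exact, and the two forms are joined by non-degenerate forms. Apply Proposition \ref{prop:twist} to $(W,\omega_0)$.
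\end{proof}

\section{Pre-symplectic forms}\label{sec:pre}

We prove the intrinsic counterpart of Theorem \ref{main}. We introduce everters, show that they allow us to extend deformations of a transversal, and use this to remove the singularities left by the wrinkling theorem.

\begin{prop}\label{prop:pre}
Let $(\cH,\Phi)$ be a formal pre-symplectic structure of corank $k\ge3$ on $M$, genuine near a closed set $A$ with relatively compact complement. Then there is a pre-symplectic form which, relative to a neighbourhood of $A$, is cohomologous to $\omega_\cH$ and homotopic to $\Phi^*\omega_\nu$ through $2$-forms of rank $2q$. If $A\neq M$, it can be chosen to contain an everter whose core lies in a ball.
\end{prop}

\subsection{Boxes, tubes and everters}

A product $P\times N$, with $N$ pre-symplectic or symplectic, carries the form pulled back from $N$. If a submanifold $N$ is transverse to the leaves and has trivial normal bundle, the leafwise exponential map identifies a neighbourhood of it with such a product $\RR^m\times N$.

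A \emph{box} is a form-preserving embedding of $Q\times\bar U$, where $Q\subset\RR^k$ is a cube and $\bar U$ is a closed $2q$-ball with some symplectic form. Its \emph{boundary plaques} are the $Q\times\{u\}$ with $u\in\partial\bar U$. A \emph{tube} is a form-preserving embedding of $P\times N$, where $P$ is a closed $(k-1)$-manifold and $N$ has corank one.

\begin{lemma}\label{lem:join}
Take two disjoint boxes and an open set $O$ containing a boundary plaque of each. Suppose that the complement of the boxes in $O$ is connected. Then the union of $O$ and the boxes contains a larger box which restricts to the given ones, up to a reflection of $Q$ chosen in advance. It can follow any homotopy class of arcs.
\end{lemma}

\begin{proof}
Join the centres of the two plaques by an embedded arc that is nowhere tangent to the leaves. This condition is generic, since $2q\ge2$. Thicken the arc to a transversal connecting the two copies of $0\times\bar U$, and take a leafwise tubular neighbourhood. The claim follows from the uniqueness of tubular neighbourhoods.
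\end{proof}

A \emph{deformation} of a pre-symplectic form $\sigma$ is a path $\sigma_s=\sigma+d\alpha_s$ of pre-symplectic forms, with $\alpha_0=0$ and all $\alpha_s$ supported in one compact set. Two pre-symplectic forms are \emph{equivalent} if they differ by the differential of a compactly supported $1$-form and are joined by a compactly supported homotopy of forms of rank $2q$.

McDuff \cite{McD} showed that in corank one, maximality of the rank of $\sigma+d\alpha$ is an open and ample condition on $\alpha$. The resulting relative and parametric h-principle gives:

\begin{lemma}[McDuff]\label{lem:mcd}
Let $(N,\sigma)$ have corank one, let $Z\subset N$ be closed, and let $\alpha$ be a compactly supported $1$-form. Suppose that a compactly supported homotopy of forms of rank $2q$ joins $\sigma$ to a form equal to $\sigma+d\alpha$ near $Z$. Then there is a deformation with $\sigma_1=\sigma+d\alpha$ near $Z$.
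\end{lemma}

For the rest of the paper we fix the following objects.
\begin{itemize}
\item $F\subset\RR^{k-1}$ is a disc if $k=3$, and a copy of $S^1\times D^{k-2}$ if $k\ge4$. Thus $Y\cong\partial F$ is connected and $\chi(Y)=0$. The double of $F$ is denoted $\hat F$.
\item $Y\times\RR\subset\RR^{k-1}$ is a collar with coordinate $r$. We write $\{r\le a\}$ for the compact domain bounded by $Y\times\{a\}$, and arrange $F=\{r\le-1\}$. The last coordinate of $\RR^k$ is $b$, and $I=[-1,1]$.
\item $S$ is a large convex curve in the half-plane $r\ge0$ of the $(r,b)$-plane. It is symmetric under $b\mapsto-b$ and contains $\{0\}\times I$. We put $X=Y\times S$.
\item $e\colon X\times J\to\RR^k$, with $J=(-2,2)$, is a bicollar of $X$ whose last coordinate increases inwards and equals $r$ along $Y\times I$. We call this coordinate $r$ too, and put $\bar e(\cdot,r)=e(\cdot,-r)$.
\end{itemize}
The cube $Q$ is taken to contain $F\times I$ and the image of $e$.

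\begin{defi}
Let $E$ be the pre-symplectic manifold obtained by gluing $\RR^k\times\{\tau<\frac13\}$ and $\RR^k\times\{\tau>\frac23\}$ to $X\times J\times\RR^{2q}$, by $e\times\id$ and $\bar e\times\id$ respectively. Its \emph{core} lies over the segment $[0,1]$ of the $\tau$-axis. It is the union of $X\times0\times[0,1]$ and the two \emph{ends} $Q\times\{0\}$ and $Q\times\{1\}$. An \emph{everter} is a form-preserving embedding of a neighbourhood of the core.
\end{defi}

So an everter is a path along which the hypersurface $X$ moves through leaves and comes back inside out. The core is a union of submanifolds of codimension $2q\ge2$. Translating in $v$, we see that any neighbourhood of it contains as many disjoint everters as we like.

\begin{lemma}\label{lem:insert}
A formal pre-symplectic structure is homotopic, with support in a given ball, to one which is genuine near the core of an everter.
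\end{lemma}

\begin{proof}
First make the structure genuine near a point, so that it is given there by the projection $\RR^k\times\RR^{2q}\to\RR^{2q}$. Dilating the chart multiplies $\omega_{st}$ by a constant. This does not affect the notion of everter, since we can rescale $v$ and $u'$. So we may use all of $\RR^k\times\RR^{2q}$.

Define embeddings $e_\tau$ of $X\times\{|r|,|v|<\epsilon\}$ into $\RR^k\times\RR_v$, starting from $e\times\id$ at $\tau=\frac13$. First rotate the target by $\pi$ in the $(b,v)$-plane, then rotate the source by $\pi$ in the $(r,v)$-plane. At $\tau=\frac23$ we reach $\bar e\times\id$, composed with $b\mapsto-b$. Keeping $\tau$ and $u'$ as coordinates, we obtain a smooth embedding of a neighbourhood of the core of $E$.

Extend the function $v$ of $E$ to a function $g$ which equals the coordinate $v$ outside a compact set. Along the core, the differential of $g$ on the slices $\RR^k\times\RR_v$ defines a map $X\times[0,1]\to S^k$, constant at both ends. The first rotation contributes nothing to its degree. The second contributes, up to sign, the degree of the Gauss map of $X$, which is $\chi(Y\times D^2)=0$. By Hopf's theorem the map is null-homotopic relative to the ends. By homotopy extension, the projection is homotopic with compact support to a formal submersion which covers $(\tau,g,u')$ and is genuine near the core.
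\end{proof}

Applying Lemma \ref{lem:join} twice, we can join two boxes $Q\times\bar U_0$ and $Q\times\bar U_1$ to the ends of an everter. We get an \emph{everting tube} $X\times J\times\Theta$. Here $\Theta$ is a connected symplectic manifold containing $\bar U_0$ and $\bar U_1$, and over these the tube is $e\times\id$ and $\bar e\times\id$, up to reflections.

Suppose that $\bar U_0$ and $\bar U_1$ are copies of one symplectic ball $\bar U$, and put
\[
Z'=\big((-2,-1]\times\bar U_0\big)\cup\big([1,2)\times\bar U_1\big).
\]
A \emph{handle} is an embedding $\beta$ of $[0,1]\times\bar U$ which meets $Z'$ only at its ends and joins the two pieces of $Z'$ smoothly. If a handle $\beta$ in $J\times\Theta$ preserves the forms, then the three pieces
\begin{equation}\label{eq:close}
F\times I\times\bar U_0,\qquad Y\times I\times\beta,\qquad F\times I\times\bar U_1
\end{equation}
fit together to a tube $\hat F\times(I\times\bar U)$. This is the purpose of everters: they close up the hypersurface $F$ inside the leaves.

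\subsection{Extending deformations of a transversal}

\begin{lemma}\label{lem:ext}
Let $(M,\omega)$ be connected of corank three, and let $\RR^2\times N\subset M$ be an open product region. Let $Z\subset N$ be such that $0\times Z$ is closed in $M$, and no component of $N$ lies in the union of $Z$ and a compact set. Suppose that $M\setminus(0\times Z)$ contains an everter. Then for every deformation $\sigma_s$ on $N$, the form $\omega$ is equivalent to one which equals $\sigma_1$ near $0\times Z$.
\end{lemma}

\begin{proof}
Subdivide the time interval finely, and split the increments of $\alpha_s$ by a partition of unity. This takes us from $\sigma_0$ to $\sigma_1$ in finitely many steps, each a deformation supported inside a box of the current form. Enlarge $Z$ by a compact set containing these boxes. Each step will use one everter, and we remove from $M$ the cores of enough spare ones. After a step, the product structure survives only near $0\times Z$. But no component of a neighbourhood of $Z$ is contained in $Z$, and this is all we use. So it suffices to treat one step.

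Shrink the product region so that it misses the everter. By Lemma \ref{lem:join}, enlarge the box in $N$ until it has a boundary plaque disjoint from $Z$. After reparametrising the leaves, we have a box $Q\times\bar U_0\subset\RR^2\times N$, with the deformation supported in the interior of $I\times\bar U_0$. Let $Q\times\bar U_1$ be a translate of it in the direction of $\RR^2$, disjoint from $0\times N$.

Sets of codimension two do not disconnect, so we can join both boxes to the everter in the complement of $0\times Z$. We take the reflections in $\RR^2$, where they are harmless. The resulting everting tube misses $0\times Z$.

Choose any handle $\beta$ in $J\times\Theta$. Its image carries two forms, coming from $J\times\Theta$ and from $\bar U$, which agree near the ends. Relative to the ends the handle is an interval. So the two forms differ by the differential of a $1$-form vanishing near the ends. They are also homotopic relative to the ends, because the space of forms of rank $2q$ on $\RR^{2q+1}$ is homotopy equivalent to the simply connected space $SO(2q+1)/U(q)$. By Lemma \ref{lem:mcd}, a deformation on $(J\times\Theta)\setminus Z'$ makes $\beta$ form-preserving. Pull it back to the everting tube.

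Now we have the tube \eqref{eq:close}, which meets $0\times Z$ only in its first piece. Pull the given deformation of $I\times\bar U_0$ back to this tube.
\end{proof}

\subsection{Removing wrinkles}

Let $y\in\RR^{2q-1}$, $z\in\RR$ and $x=(x_-,x_+)\in\RR^i\times\RR^{k-i}$. The standard wrinkle is $w(y,z,x)=(y,g)$, where
\[
g=z^3-3(1-|y|^2)z-|x_-|^2+|x_+|^2,
\]
considered near the disc $K_0=\{x=0,\ |y|^2+z^2\le1\}$. Its regularised differential is obtained by replacing $\partial_zg$, near $K_0$, with a function that is positive on $\{x=0\}$. A map is \emph{wrinkled} if it is a submersion outside finitely many disjoint discs, near which it is equivalent to standard wrinkles.

The wrinkling theorem says that a formal submersion, genuine near a closed set, is homotopic relative to this set to a wrinkled map with its regularised differential \cite{EM1}, \cite[Thm.~6.1]{EGM}.

\begin{proof}[Proof of Proposition \ref{prop:pre}]
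The last assertion follows from the first: use Lemma \ref{lem:insert} and add the core to $A$. We may assume that $M\setminus A$ is connected. If $k=3$, we begin by inserting an everter in this way.

\emph{Step 1: reduction to wrinkles.} As in \cite{H}, $\cH$ is pulled back by a map from $M$ to a pre-symplectic manifold, and $\Phi$ makes this map formally transverse to the leaves. Transversality is an open relation, invariant under diffeomorphisms. So it can be achieved by a $\mathcal C^0$-small homotopy near the codimension one skeleton of a fine triangulation \cite{Gr86,EM3}. On each top simplex $\cH$ is then given by a single map to $\RR^{2q}$, and we apply the wrinkling theorem there.

It remains to remove one wrinkle, keeping the other wrinkles and some spare everters out of the way. We have an embedding $\iota$ of a neighbourhood of $K_0$ under which $\omega_\cH$ becomes $w^*\Omega$. Here $\Omega$ is a symplectic form near $w(K_0)$, and we only consider points mapped to its domain. Changing the signs of $g$ and $z$ if necessary, we have $i\le k/2$, hence $k-i\ge2$. Put $a=\sqrt{1-|y|^2}$ and
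\[
K_2=\{|y|\le1,\ x_+=0,\ z\le a,\ g\ge-2a^3\},\qquad K_1=K_2\cap\{x=0\}.
\]
On $\{x_+=0\}$ we have $g+2a^3=(z-a)^2(z+2a)-|x_-|^2$. Hence $K_2$ is compact, $K_1=\{x=0,\ |y|\le 1,\ -2a\le z\le a\}$, and $w(K_2)=w(K_0)$.

\emph{Step 2: extending $\iota$ from $K_{l-1}$ to $K_l$, for $l=1,2$.} We have $K_l\setminus K_{l-1}=P\times\tilde Z$, a closed subset of a submanifold $P\times\tilde N$ which is transverse to the leaves and misses $K_{l-1}$:
\begin{itemize}
\item For $l=1$, $P$ is a point, and $\tilde N$ is the product of $\{z<0,\ |y|^2+z^2>1\}$ with one $x_+$-axis.
\item For $l=2$, $P=S^{i-1}$ and $P\times\tilde N=\{x_+=0,\ x_-\ne0\}$ in polar coordinates. If $i=0$ there is nothing to do.
\end{itemize}
In both cases the normal bundle is trivial of rank $m\ge2$, and the form is pulled back from a form $\sigma$ of corank one on $\tilde N$.

Let $N\subset\tilde N$ consist of the points at distance less than $\epsilon$ from $K_{l-1}$, where $\epsilon$ is so small that $\iota$ is defined there. The set $N$ is connected. Flow along $\partial_z$ if $l=1$, and along $-\partial_{|x_-|}$ if $l=2$, with a cut-off. This gives a compactly supported isotopy $\psi_s$ of $\tilde N$ with $Z:=\psi_1(\tilde Z)\subset\tilde Z\cap N$. Cut off the homotopy $(\psi_s)_*\sigma$ and its primitive away from $Z$. Lemma \ref{lem:mcd} then gives a deformation on $N$ with $\sigma_1=(\psi_1)_*\sigma$ near $Z$. The set $N\setminus Z$ contains points with $|y|>1$ arbitrarily close to $K_{l-1}$, so it is not relatively compact in $N$.

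We claim that, in the complement of $\iota(K_{l-1})$, the form is equivalent to one that equals $\sigma_1$ near $\iota(P\times Z)$. For $k=3$ we have $m=2$ and $\dim P=0$, and the claim is Lemma \ref{lem:ext}.

For $k\ge4$ we use the proposition for $k=3$, whose proof does not depend on this case. It lets us replace the form on $\RR^2\times N$ by an equivalent one containing an everter away from $0\times N$. Apply Lemma \ref{lem:ext} to this manifold. Now $\RR^m\times P$ contains an open set $\RR^2\times P'$, where $P'$ is closed and $0\times P\subset0\times P'$. Indeed, take $P'=P$ if $m=2$, and $P'=S^{m-2}\times P$ otherwise. Pulling the result back from $\RR^2\times N$ to $\RR^2\times P'\times N$ proves the claim.

Consider $\iota\circ(\id\times\psi_1)$, defined in product coordinates near $P\times\tilde Z$. It glues with $\iota$ near $K_{l-1}$ to an embedding of a neighbourhood of $K_l$, which pulls the new form back to $w^*\Omega$.

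\emph{Step 3: cancellation near $K_2$.} Choose a smooth function $\varrho(y,z)\ge0$, non-decreasing in $z$, with zero set $\{|y|\le1,\ z\le a\}$. For instance, take $\varrho=\varphi(|y|^2-1)+\varphi(z)\varphi(|y|^2+z^2-1)$, where $\varphi$ is non-decreasing and vanishes exactly on $(-\infty,0]$. Put $a=0$ for $|y|>1$, and let $\ell_0(y)$ be smooth and within $\delta$ of $-2a^3-4\delta$. Let $\mu$ be smooth with $0\le\mu'\le1$, with $\mu(s)=0$ for $s\le-\delta$, and with $\mu(s)=s$ for $s\ge\delta$. Set
\[
\ell=\ell_0+\delta z+\Lambda(\varrho+|x_+|^2),\qquad \tilde g=g-\mu(g-\ell).
\]
Fix a compact neighbourhood of $K_2$. As $\delta\to0$ and $\Lambda\to\infty$, the part of it where $\tilde g\ne g$ shrinks to $K_2$. Moreover the linear homotopy from $w$ to $(y,\tilde g)$ stays in the domain of $\Omega$.

We have $d\tilde g=(1-\mu')\,dg+\mu'\,d\ell$, and $\mu'=1$ near $K_0$. The $x_+$-component of $d\tilde g$ is a positive multiple of $x_+$. The $x_-$-component is $-2(1-\mu')x_-$. The $z$-component is positive where $\mu'=1$, and also on $\{x=0\}$. So $(y,\tilde g)$ is a submersion. The same three facts show that its differential is linearly homotopic to the regularised differential of $w$, through surjective maps. The wrinkle is removed.
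\end{proof}

\section{Changing the symplectic form}\label{sec:twist}

In this section we show that a coisotropic submanifold with an everter survives any formally trivial change of the symplectic form. We first confine the change to finitely many boxes. Then we build a device which lifts a small piece of a box in the conormal direction. Finally we use many copies of it to move the submanifold out of the way. Here $\dim W=2q+2k$ and $k\ge3$.

\subsection{Twists}

\begin{defi}
A \emph{twist} of $(W,\omega)$ is a $1$-form $\theta$ together with a path $\eta_s$ of non-degenerate $2$-forms from $\omega$ to $\omega+d\theta$. It is \emph{trivial} on an open set if $\theta=0$ and $\eta_s=\omega$ there.

A \emph{modification} of a twist is a composition of the following moves:
\begin{enumerate}
\item homotoping $\eta_s$ relative to its endpoints;
\item adding an exact form to $\theta$;
\item for a compactly supported isotopy $f_s$, replacing $\eta_s$ by $f_s^*\eta_s$ and $\theta$ by $f_1^*\theta+\int_0^1f_s^*(\iota_{\dot f_s}\omega)\,ds$.
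\end{enumerate}
\end{defi}

A modification changes $\eta_1$ only by an isotopy. Pulling a twist back by a Hamiltonian diffeomorphism is a modification.

\begin{prop}\label{prop:twist}
Let $C\subset(W,\omega)$ be a closed connected coisotropic submanifold of codimension $k\ge3$. Suppose that it contains an everter whose core is null-homotopic in $C$. Then for every twist, $C$ is isotopic to a submanifold which is coisotropic for $\eta_1$.
\end{prop}

We will move $C$ through $\omega$-coisotropic submanifolds, and modify the twist, until the twist is trivial near $C$.

We use the following h-principle of Gromov, in its relative form; see \cite[\S3.4.2]{Gr86} and \cite[Thm.~12.1.1]{EM3}.

\begin{thm}[Gromov]\label{thm:gr}
Let $V$ and $W$ be symplectic manifolds with $\dim V\le\dim W-2$. Let $K\subset V$ be a compact polyhedron of positive codimension, and $K_0$ a subpolyhedron. Let $f\colon V\to W$ be an embedding, together with a homotopy of injective bundle maps from $df$ to an isosymplectic one. Assume that this homotopy is constant near $K_0$, and that $f^*\omega_W-\omega_V$ vanishes in $H^2(K,K_0)$.

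Then, near $K$ and relative to a neighbourhood of $K_0$, these data are homotopic to an isosymplectic embedding with the constant homotopy. The underlying isotopy of $f$ is $\mathcal C^0$-small.
\end{thm}

Call a submanifold of $W$ \emph{subcritical} if it is locally contained, with positive codimension, in a symplectic submanifold of codimension two. Isotropic submanifolds of dimension $k$ are subcritical. So are hypersurfaces of $C$ which are transverse to the leaves.

\begin{lemma}\label{lem:sub}
Let a twist be trivial near a closed set $A$, and let $K$ be a compact subset of a subcritical submanifold. Then a modification, supported in any given neighbourhood of $K\setminus A$, makes it trivial near $A\cup K$.
\end{lemma}

\begin{proof}
Triangulate finely and use induction over the simplices. This reduces us to a simplex $\Delta$ in a symplectic submanifold $V$ of codimension two, with the twist trivial near $\partial\Delta$. Choose automorphisms $G_s$ of $TW$ with $G_s^*\eta_s=\omega$, equal to the identity for $s=0$ and near $\partial\Delta$. Their restrictions to $TV$ are the data needed to apply Theorem \ref{thm:gr} to the inclusion $(V,\omega)\to(W,\eta_1)$.

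The normal bundle of $V$ has rank two, and $Sp(2,\RR)\subset GL^+(2,\RR)$ is a homotopy equivalence. So, using the symplectic neighbourhood theorem, the resulting isotopy and homotopy extend from $V$ to $W$. We may therefore assume $\eta_s=\omega$ near $\Delta$. Then $\theta$ is closed near $\Delta$ and zero near $\partial\Delta$. If $\dim\Delta\ne1$, we remove it by subtracting an exact form.

If $\Delta$ is an arc, we first make $\int_\Delta\theta$ vanish. To do so, push $\Delta$ across a long thin symplectic strip of the required signed area, embedded in a small ball where $\eta_s=\omega$. Arcs have standard neighbourhoods, so this isotopy can be taken symplectic near $\Delta$.
\end{proof}

\begin{lemma}\label{lem:holes}
After a modification, there are finitely many disjoint boxes in $C$ such that the twist is trivial near the complement in $C$ of their interiors. These boxes miss the core of the everter, and their transversals are convex subsets of $\RR^{2q}$.
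\end{lemma}

\begin{proof}
We call these boxes \emph{holes}. By Lemma \ref{lem:sub} we may assume that the twist is trivial near the core. Cover $C$ by compact sets $B_1,\dots,B_n$, each lying in a chart in which $\omega|_C$ is the constant form of $\RR^k\times\RR^{2q}$.

Suppose that we have a compact set $G\subset C$ containing the core, $B_1,\dots,B_{j-1}$ and all holes chosen so far. Suppose also that the twist is trivial near $G$ minus the interiors of the holes. In the chart of $B_j$, take a fine linear grid of parallelepipeds whose facets are transverse to the leaves. Add to $G$ the cells that meet it. If the grid is fine enough, the hypothesis on $G$ still holds.

By Lemma \ref{lem:sub}, make the twist trivial near the boundaries of the other cells that meet $B_j$. The interior of such a cell is convex, so it is leafwise diffeomorphic to the product of $\RR^k$ with its projection to $\RR^{2q}$. Hence it contains a box which covers all of its points near which the twist is not trivial. These boxes are the new holes.
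\end{proof}

We remove the holes one at a time, setting aside a spare everter for each.

\subsection{A device for lifting}

Fix a hole, and let $U^+$ be the interior of its transversal. Choose $L$ so that the image of $e$ lies in $\{|r|,|b|<L\}$. After reparametrising the leaves, we may assume two things. First, the plaques of the hole are large enough to contain all the sets mentioned below. Second, the twist is trivial near the whole hole except for a compact subset of the interior of $B\times N_0$. Here:
\begin{itemize}
\item $B\subset F$ is a ball disjoint from the collar;
\item $N_0$ is a compact subset of $(2L,3L)\times U$, where $U$ is convex and open with $\bar U\subset U^+$.
\end{itemize}
Put $N_1=[-L,4L]\times\bar U$.

By Gotay's theorem \cite{Go}, a neighbourhood of the hole is the part $|\xi|,|p|\le\rho$ of a chart
\[
T^*\RR^{k-1}\times T^*\RR\times U^+\ \ni\ (x,\xi;\,b,p;\,u),
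\]
in which $C=\{\xi=p=0\}$. We take $\rho$ so small that the twist is trivial on the fibres over the complement of the interior of $B\times N_0$. The given twist plays no further role in this subsection.

Let $\bar U_*\subset U$ be a small cube centred at $0$, and let $u_0,u_1$ be two interior points on the $\tau$-axis. Put
\[
\Pi=\{|r|,|b|\le L,\ u\in\bar U_*,\ |\xi|,|p|\le\rho/4\}.
\]
Draw disjoint rays from $u_0$ and $u_1$ to points of $U^+\setminus\bar U$. Join the plaques over their endpoints to the everter, avoiding the other holes and the part of this hole over $\bar U$. For the reflection we use $b\mapsto-b$. We choose the joining arcs so that the union of the hole, the joining boxes and the core is null-homotopic in $C$.

We get an everting tube $X\times N$ with $N=J\times\Theta$, where $\Theta$ is a neighbourhood of an arc $\gamma$ from $u_0$ to $u_1$. By Gotay's theorem again, a neighbourhood of the tube is an open subset of $T^*X\times\hat N$, where $\hat N=T^*J\times\Theta$. These coordinates are compatible with the chart at both ends.

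Let $D\subset\hat N$ be a thin symplectic half-disc which is transverse to $N$ and meets it in the boundary arc $c=0\times\gamma$. Let $c'$ be the other boundary arc. The submanifold $X\times D$ is subcritical.

\begin{lemma}\label{lem:arch}
After changing the embedding of a neighbourhood of $X\times D$ away from $C$, we may assume that $X\times c'$ lies in the interior of $\Pi$.
\end{lemma}

\begin{proof}
By the choice of the joining arcs, the map $X\times c\to C$ is homotopic relative to its ends to a map into $\Pi\cap C$. This homotopy lifts to the normal sphere bundle of $C$. So $X\times c'$ is homotopic into $\Pi$, in $W\setminus C$ and relative to its ends. Since $\dim W\ge2k+2$, the homotopy can be replaced by an isotopy. Extend it to an ambient isotopy $f_s$, compactly supported in $W\setminus C$.

Apply Lemma \ref{lem:sub} to the twist $f_s^*\omega$, first near $X\times c'$ and then near $X\times D$. This corrects $f_1$ to an embedding which is symplectic near $X\times D$ and still sends $X\times c'$ into the interior of $\Pi$.
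\end{proof}

Let $\hat B\subset\hat N$ be a small regular neighbourhood of the arc formed by $c'$ and the segments $[-1,0]\times\{u_0\}$ and $[0,1]\times\{u_1\}$. An arc in $\hat N$ has a standard neighbourhood $T^*[0,1]\times\RR^{2q}$. So for tiny balls $\bar U_0\ni u_0$ and $\bar U_1\ni u_1$, translates of each other, there is a form-preserving handle $\beta$ in the interior of $\hat B$ whose central arc is homotopic to this one. Note that $\beta$ does not lie in $N$.

Let $\cG$ be the product of $\hat B$ with a disc bundle of $T^*X$ of small radius $t_0$. It lies in the interior of $\Pi$. Let $\Sigma=I\times[0,t_0]\subset T^*I$. As in \eqref{eq:close}, the pieces
\[
F\times\Sigma\times\bar U_0,\qquad Y\times\Sigma\times\beta,\qquad F\times\Sigma\times\bar U_1
\]
form a coisotropic submanifold $\hat F\times\Sigma\times\bar U_0$, which we call the \emph{slab}. In the third piece $\Sigma$ may be reflected by $(b,p)\mapsto(-b,-p)$. For small $t_0$ the slab is embedded, and it meets $C\cup X\times(\hat B\cup D)$ only in its \emph{bottom} $\{p=0\}$.

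Suppose that a coisotropic submanifold contains the bottom and meets the slab nowhere else. Let $g$ be supported in the interior of $I\times\bar U_0$, with $0\le g\le t_0$. Then we can replace the bottom by $\hat F\times\mathrm{graph}(g)$. This is an isotopy through coisotropic submanifolds, because every hypersurface of $\Sigma\times\bar U_0$ is coisotropic. Over $F$ it replaces $\{p=0\}$ by $\{p=g+g^-\}$, where $g^-$ is supported over $\bar U_1$. We call this operation \emph{lifting by $g$}.

We need many copies of this device, of different sizes.

\begin{defi}
Let $C'$ be a coisotropic submanifold. A \emph{circuit} for $C'$ is an embedding $j$ of a neighbourhood of $\cG\cup(X\times c)$ into $W$, such that $j^{-1}(C')=C$ and $j^*\omega=\lambda\omega$ for a constant $\lambda>0$. It is \emph{fillable} if it extends, with the same properties, to a neighbourhood of $\cG\cup(X\times D)$. We call $j(X\times D)$ a \emph{filling}.
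\end{defi}

The inclusion is a fillable circuit for $C$.

\begin{lemma}\label{lem:move}
Let $j$ be a fillable circuit for $C'$, extended over a filling, and let $f_s$ be an ambient isotopy. Suppose that $(f_sj)^*\omega=\lambda_s\omega$ near $\cG\cup(X\times c)$, and that $\int_D(f_1j)^*\omega=\lambda_1\int_D\omega$. Then $f_1j$ is a fillable circuit for $f_1(C')$, with a filling in any neighbourhood of $f_1j(X\times D)$.
\end{lemma}

The hypotheses hold in particular if $f_s$ is the identity near the circuit.

\begin{proof}
Near $\cG\cup(X\times D)$, consider the forms $\eta_s=\lambda_s^{-1}(f_sj)^*\omega$. They equal $\omega$ near $\cG\cup(X\times c)$. The relative cohomology group in degree two is $H^2(X\times D,X\times\partial D)=\RR$, and it is detected by integrating over $D$. So $\eta_1-\omega$ has a primitive which vanishes near $\cG\cup(X\times c)$. Apply Lemma \ref{lem:sub} to this twist and to $X\times D$.
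\end{proof}

\begin{lemma}\label{lem:ridge}
Let $j$ be a circuit for $C'$, extended over a filling. Then $C'$ is isotopic, through coisotropic submanifolds, to one containing $j(X\times\beta)$. The isotopy takes place in $j(X\times O)$, for any given neighbourhood $O$ of $\hat B\cup D$ in $\hat N$, and it fixes $j(X\times Z')$.
\end{lemma}

\begin{proof}
Any compactly supported smooth isotopy of the hypersurface $N$ in $O$ induces an isotopy of $C'$ through coisotropic submanifolds. Choose a smooth handle $\beta_0\subset N$ which follows $c$. The half-disc $D$ shows that the central arcs of $\beta_0$ and $\beta$ are homotopic in $O\setminus Z'$, relative to their ends. Since $\dim O\ge4$, they are isotopic. We can match the normal framings by twisting $\beta_0$, because $\pi_1SO(2q)\to\pi_1SO(2q+1)$ is onto. So an isotopy of $O$ which fixes $Z'$ carries $\beta_0$ to $\beta$. Apply it to $N$.
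\end{proof}

\subsection{Removing a hole}

\begin{proof}[Proof of Proposition \ref{prop:twist}]
We remove the chosen hole without touching the other holes or the spare everters. Every application of Lemma \ref{lem:sub} is made relative to the closed sets on which we have already made the twist trivial. The constants $t,\delta,\delta',\lambda$ below are chosen in this order.

\emph{Step 1: a graph made of many small lifts.} For an increasing embedding $\kappa$ of the $\tau$-range of $\bar U_*$ into $\RR$, and a point $(b_0,v_0,u_0')$, define
\[
T(b,p,\tau,v,u')=\big(b_0+\lambda b,\ p,\ \kappa(\tau),\ v_0+\lambda v/\kappa'(\tau),\ u_0'+\sqrt\lambda\,u'\big).
\]
This map multiplies the symplectic form of $T^*\RR\times\RR^{2q}$ by $\lambda$.

Through each point of $N_0$ there is a segment in the $\tau$-direction which leaves $N_0$ for good before it leaves $\RR\times U$. So, for small $\lambda$, we can choose $T$ to send $(0,u_0)$ to that point, $[-L,L]\times\bar U_*$ into $(2L,3L)\times U$, and $I\times\bar U_1$ outside $N_0$. The last two properties persist when $(b_0,v_0,u_0')$ varies slightly.

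Fix $g\ge0$, supported in the interior of $I\times\bar U_0$, with $g(0,u_0)>2$. By compactness, finitely many functions $\kappa$ suffice for the images of $\{g>2\}$ to cover $N_0$.

In the \emph{rescaled coordinates} $(b/\lambda,\tau,v/\lambda,u'/\sqrt\lambda)$, the maps $T$ with a given $\kappa$ are translates of one map that does not depend on $\lambda$. Choose a lattice of translations so fine that the images of $\{g>2\}$ still cover $N_0$. Keep the finitely many maps $T$ that are needed, and call them \emph{sites}. Split the lattice into cosets of a sublattice, so coarse that the sites of one coset send a slight enlargement of $[-L,L]\times\bar U_*$ to disjoint sets. The sites then fall into $m$ \emph{layers}, one for each $\kappa$ and each coset. The number $m$ does not depend on $\lambda$.

For a function $h$ compactly supported in $\RR\times U$, put
\[
\Psi_{h,b_0}(b,p,u)=\big(b,\ p+h(b,\phi^bu),\ \phi^bu\big),
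\]
where $\phi^b$ is the Hamiltonian flow of $h$ with time $b$, normalised by $\phi^{b_0}=\id$. This is a symplectomorphism which takes $\{p=0\}$ to the graph of $h$.

We define functions $h_0=0,h_1,\dots,h_m$, depending on a parameter $t>0$. For a site $T$ of layer $l$, put $\tilde T=\Psi_{h_{l-1},b_0}\circ T$. The graph of $h_l$ is obtained from that of $h_{l-1}$ by replacing each $\tilde T(\{p=0\})$ with $\tilde T(\{p=t(g+g^-)\})$.

By induction on $l$, each derivative of $h_l$ in the rescaled coordinates is $O(t)$, uniformly in $\lambda$. Hence $\tilde T$ is uniformly $O(t)$-close to $T$ in these coordinates. So we can fix $t$, independently of $\lambda$, with the following properties:
\begin{itemize}
\item $tg\le t_0$ and $|h_l|\le\rho/4$;
\item within a layer, the images under the $\tilde T$ of the enlarged boxes are disjoint;
\item $h_m\ge t$ on $N_0$.
\end{itemize}
For the last property, note that the terms coming from $g$ are non-negative, and that those coming from $g^-$ vanish on $N_0$.

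\emph{Step 2: making room.} Choose a vector field $\zeta$ on $\RR^{k-1}$, supported in the plaques, whose time-one flow carries $\{r\le3L\}$ off $B$. Choose a function $\chi(b,p,u)$, supported in $0<p<\rho$, which equals $1$ for $(b,u)\in N_1$ and $t\le p\le\rho/2$. On $\{\xi=0\}$, the Hamiltonian flow of $\chi\cdot\langle\xi,\zeta\rangle$ moves only $x$, along $\chi\zeta$. Cut this Hamiltonian off in $\xi$, and pull the twist back by its time-one map. This changes nothing near $C$, and makes the twist trivial near
\[
\cT_1=\{\xi=0,\ r\le3L,\ (b,u)\in N_1,\ |p|\le\rho/2,\ \text{and }p\ge t\text{ if }(b,u)\in\mathrm{int}\,N_0\}.
\]

The submanifold $\{r=2L,\ \xi=0\}$ is subcritical. Indeed it has codimension $k-2\ge1$ in $T^*Y\times T^*\RR\times U^+$. By Lemma \ref{lem:sub}, we can make the twist trivial also near
\[
\cT_2=\{|r-2L|\le\delta,\ |\xi|\le\delta,\ (b,u)\in N_1,\ |p|\le\rho/2\}
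\]
for some $\delta>0$. We have no control over $\delta$. This is why we need many small devices instead of one large one.

\emph{Step 3: the induction over layers.} Put $r_l=2L-10Ll\delta'$, where $10L(m+1)\delta'<\delta$, and
\[
R_l=\{r\le r_l-L\delta',\ (b,u)\in N_1,\ |\xi|,|p|\le\rho/2\}.
\]
We construct isotopic coisotropic submanifolds $C_0=C,C_1,\dots,C_m$ such that:
\begin{enumerate}
\item[(a)] $C_l\cap R_l$ is the graph $\{\xi=0,\ p=h_l\}$;
\item[(b)] after a modification, the twist is trivial near $\cT_1\cup\cT_2$, and near $C_l\setminus R_l$ except in the other holes;
\item[(c)] the inclusion is a fillable circuit for $C_l$.
\end{enumerate}
This will finish the proof, because $C_m\cap R_m\subset\cT_1$ by Step 1.

For a site $T$ of layer $l$, define $j_T\colon\Pi\to R_{l-1}$ as follows. It acts by $\tilde T$ on $(b,p,u)$. On $x$ it fixes $Y$ and sends $r$ to $r_l+\delta'r$. On $\xi$ it acts by $\lambda$ times the cotangent lift. Then $j_T^*\omega=\lambda\omega$. We fix $\lambda\le\delta'$ so small that all the sets $j_T(\Pi)$ lie in $\cT_2$.

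\emph{Step 4: each $j_T$ extends to a fillable circuit for $C_{l-1}$.} Use $\Psi_{h_{l-1},0}$ as coordinates on $R_{l-1}$. In them $C_{l-1}$ is the zero section, and the inclusion of $\Pi$ is unchanged. The map $j_T$ is the conformal lift of two maps: a diagonal affine map of $(r,b)$, and a conformally symplectic embedding of $\bar U_*$ into $U$. So $j_T$ is joined to the inclusion by maps of the same kind which do not enlarge $\xi$ and $p$. To see this, shrink $\bar U_*$, move it, change the affine map, and expand $\bar U_*$ again.

We now drag $X\times c$ along. Extend the isotopy of $\bar U_*$ to the arc $\gamma$, keeping it fixed outside $U$. Then displace the part outside $U$ slightly to a parallel arc, a different one for each site. Since arcs have standard neighbourhoods, this isotopy can be made conformally symplectic near $\gamma$, with the same factor as on $\bar U_*$.

Over the points of the two rays, we move the curve $S$ by positive diagonal affine maps of the $(r,b)$-plane. These interpolate between the map used over $\bar U_*$ and the identity at the far ends of the rays. This gives an isotopy of the tube near $X\times c$. By Gotay's theorem with parameters, it extends to an isotopy of circuits for $C_{l-1}$. By isotopy extension, this is induced by an ambient isotopy preserving $C_{l-1}$.

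We are free to prescribe the final affine maps, since they range over a convex set. We let $S$ shrink to a tiny curve as soon as $u$ leaves the image of $\bar U_*$. While still over the enlarged box of $T$, it moves to the strip $r_l+2L\delta'<r<r_l+3L\delta'$. It stays in this strip as long as $u\in\bar U$. The tiny curves follow arcs in the space of $(r,b,u)$, which has dimension at least four. So generically the circuits of layer $l$ are pairwise disjoint. Each is also disjoint from $R_l$, from the inclusion circuit, and from the sets $j_{T'}(\Pi)$ of the other sites of the layer.

Finally we arrange the area condition of Lemma \ref{lem:move}. Push a short piece of $c$ across a long strip, embedded near $c$ in $N=J\times\Theta$ as a spiral ramp transverse to the leaves. Its signed area can be any real number. Arcs transverse to the leaves have standard neighbourhoods in $N$, so this is again an isotopy of circuits. By (c) and Lemma \ref{lem:move}, the resulting circuit is fillable.

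\emph{Step 5: lifting.} We treat the sites of layer $l$ one at a time. Let $j$ be the circuit of the current site $T$. Its slab is the image under $j_T$ of the part of the slab in $\Pi$, continued as a product over $\{r\le r_l-L\delta'\}$.

Let $R$ be the union of $R_l$, the sets $j_{T'}(\Pi)$ of the remaining sites, and the part of this slab outside a small neighbourhood of $j(\cG)$. The set $R$ is compact and disjoint from the circuit. It meets the current submanifold in a graph, and each of its fibres is star-shaped about the point of this graph.

Flow along the radial vector field about the graph, cut off near $R$. This preserves the submanifold and moves the filling off $R$. By Lemma \ref{lem:move} there is a filling disjoint from $R$. It is subcritical, so by Lemma \ref{lem:sub} we can make the twist trivial near it. Recall that $j(\cG)\subset\cT_2$.

Now apply Lemma \ref{lem:ridge}, with $O$ so small that the isotopy avoids $R$ and stays where the twist is trivial. The new submanifold contains the bottom of the slab and meets the slab nowhere else. Lift by $tg$. Inside $R_l$ this adds the contribution of $T$ to $h_l$. Outside $R_l$ it takes place in $\cT_2$.

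Both isotopies extend to ambient isotopies which are the identity near the remaining circuits and near the inclusion circuit. By Lemma \ref{lem:move}, these circuits stay fillable. When all sites of the layer have been treated, (a), (b) and (c) hold for $C_l$.
\end{proof}

\section{Applications, and the case of codimension two}\label{sec:app}

We give two consequences of Theorem \ref{main} in which the formal data come for free. Then we show that its hypotheses $q\ge1$ and $k\ge3$ cannot be dropped.

\begin{cor}\label{cor:stab}
Let $C$ be a closed coisotropic submanifold of $(W^{2n},\omega)$ of codimension $3\le k<n$.
\begin{enumerate}
\item Let $C'$ be any submanifold isotopic to $C$. Then $C'$ is isotopic to a coisotropic submanifold inside each of its neighbourhoods.
\item Let $\omega_s$ be a path of symplectic forms with $\omega_0=\omega$ and $[\omega_s|_C]$ constant. Then $C$ is isotopic to an $\omega_1$-coisotropic submanifold inside each of its neighbourhoods.
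\end{enumerate}
\end{cor}

\begin{proof}
Take for $\cH$ the structure defined by $\omega|_C$. The isotopy in (1), and the path in (2), provide the homotopy of bundle maps.
\end{proof}

\begin{remark}
Part (1) applies to the graph of any section $\alpha$ of the normal bundle which lies in a tubular neighbourhood. The graph itself is coisotropic only if $\alpha$ solves the Maurer-Cartan equation \cite{OP,SZ}. Nevertheless it is always a Hausdorff limit of coisotropic submanifolds isotopic to it.
\end{remark}

\begin{cor}\label{cor:hyp}
Let $C\subset\RR^{d+1}$ be a closed connected hypersurface which bounds a compact domain of Euler characteristic zero. Let $3\le k\le d-2$, with $d+k$ even. Then $C$ is isotopic in the standard symplectic $\RR^{d+k}$ to a coisotropic submanifold.
\end{cor}

\begin{proof}
The Gauss map of $C$ has degree zero, so it is null-homotopic. Hence $d\iota$ is homotopic to a bundle map $G$ onto a fixed $d$-plane, which we may take to be coisotropic. Let $\cH$ be given by a constant map to $\RR^{d-k}$. Let $\Phi$ be $G$ followed by the projection to the symplectic quotient of this plane.
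\end{proof}

For example, $S^a\times S^b$ satisfies the hypothesis whenever $a$ is odd and $b\ge1$. So $S^3\times S^2$ is a coisotropic submanifold of $\RR^8$, and hence of every symplectic $8$-manifold.

\begin{remark}\hspace{0cm}
\begin{enumerate}
\item Theorem \ref{main} fails for $q=0$. The same argument makes $S^3\times S^2\subset\RR^{10}$ formally Lagrangian, but no closed simply connected manifold is Lagrangian in $\RR^{2n}$ \cite{Gr85}.

\item It fails for $k=2$ and every $q\ge1$. Let $C=T^2\times T^{2q}$, with $\cH$ given by the second projection. Choose $\Phi$ whose kernel is the pullback of $TS^2$ under a map $T^2\to S^2$ of degree $\pm1$. Choose the sign so that $\int_Ce(\ker\Phi)\wedge\omega_\cH^q>0$. By Gromov's theorem for open manifolds \cite{Gr86}, the total space $W$ of $(\ker\Phi)^*$ has a symplectic form which makes $C$ formally coisotropic with these data.

Suppose that $C$ were isotopic to a coisotropic submanifold. The tangent bundle of its leaves is dual to the normal bundle, so the integral above would be the average Euler characteristic of the leaves for the transverse measure $\omega^q$. By Connes' theorem \cite{Co}, if this average is positive then some leaf is a sphere. But $\pi_2(C)=0$, so the Euler class vanishes on spheres.

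\item Theorem \ref{main} is an existence statement. We do not prove a parametric version, nor a version for Poisson manifolds.
\end{enumerate}
\end{remark}

\end{document}
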